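\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{hyp}{Hypothesis}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ref}{\mathsf{R}}

\begin{document}

\title[Edge and cusp universality of Gelfand--Tsetlin patterns]
{Edge and cusp universality of Gelfand--Tsetlin patterns for every $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

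\begin{abstract}
Fix the top row of a Gelfand--Tsetlin pattern, and let each further row consist of the
zeros of a randomly weighted logarithmic derivative of the row above. Exponential weights
give the uniform measure, and Gamma weights give the $\beta$-corners process. We allow any
positive weights with mean $1$, variance $2/\beta$ and finite moments.

We find the local limits of these patterns along the edge of the liquid region, for every
$\beta>0$. The top row is only required to converge weakly and to avoid a neighbourhood of
one real point. At a smooth point of the edge the limit is the Airy$_\beta$ line ensemble.
At a cusp it is a process, Pearcey$_\beta$, which we construct for all $\beta>0$ and which
reduces to the Pearcey process when $\beta=2$. The same results hold for Dyson Brownian
motion with general initial data. The proof is by coupling, and uses no formula for the
correlation functions.
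\end{abstract}

\maketitle

\section{Introduction}

The corners of a randomly rotated matrix give one of the basic models of interlacing
particles. Conjugate a Hermitian matrix with eigenvalues $x_1^{(n)}\ge\dots\ge x_n^{(n)}$ by
a Haar unitary, and let $\lambda_1^{(r)}\ge\dots\ge\lambda_r^{(r)}$ be the eigenvalues of the
$r\times r$ corner of the result. These form a uniformly distributed Gelfand--Tsetlin
pattern with top row $x^{(n)}$ (Baryshnikov, \cite{Bar}). Metcalfe, \cite{Met}, proved that
the Sine kernel governs the bulk of level $r\approx\alpha n$, assuming only that the empirical
distribution of $x^{(n)}$ has a weak limit $\mu$. His proof rests on a determinantal structure.

That structure is special to the unitary group, but the following description of the pattern
is not. Given $\lambda^{(r)}$, let $\lambda^{(r-1)}$ be the zeros of the polynomial
\begin{equation}\label{eqStep}
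\Big(\sum_{j=1}^r\frac{w_j}{z-\lambda_j^{(r)}}\Big)\prod_{j=1}^r\big(z-\lambda_j^{(r)}\big),
\end{equation}
where the weights $w_j$ are independent copies of a random variable $w$, drawn afresh on
each level. When $w$ is Gamma distributed with shape $\beta/2$, this is the
\emph{$\beta$-corners process} with top row $x^{(n)}$ (see \cite{Ner,FR,GM,NV}). The values
$\beta=1,2,4$ correspond to real, complex and quaternion matrices. Throughout the paper we
assume only the following.

\begin{hyp}\label{hypW}
$w>0$ almost surely, $\E w=1$, $\operatorname{Var}w=2/\beta$ for some $\beta\in(0,\infty)$,
and all moments of $w$ are finite.
\end{hyp}

As $\alpha$ varies, the bulks of the levels sweep out the \emph{liquid region}. Its
\emph{edge} is a curve which is smooth except at cusps, where a gap in the spectrum closes.
Our main result, stated precisely in Section \ref{secR}, describes the particles at both
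kinds of point.

\begin{thm}\label{thI}
For every $\beta>0$ there is a process $\cP^\beta$, indexed by $\Z\times\R$, with the
following property. For any weights satisfying Hypothesis \ref{hypW} and any top rows
satisfying Hypothesis \ref{hypTop}, the rescaled pattern converges to the Airy$_\beta$ line
ensemble at a smooth point of the edge, and to $\cP^\beta$ at a cusp.
\end{thm}

For $\beta=2$, such limits have been found by determinantal methods. See Petrov, \cite{Pet},
and Duse and Metcalfe, \cite{DM}, for smooth edges of discrete patterns, and \cite{OR,HYZ} for
cusps of lozenge tilings. For general $\beta$, the Airy$_\beta$ point process is due to
Ram\'irez, Rider and Vir\'ag, \cite{RRV}. The line ensemble is due to Gorin, Xu and Zhang,
\cite{GXZ}, and Huang and Zhang, \cite{HZ}, and it is obtained in \cite{GXZ} as the edge limit
of the \emph{Gaussian} $\beta$-corners process. Keating and Xu, \cite{KX}, treat the edge of
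$\beta$-additions of Gaussian and Laguerre ensembles, and Bao and Xu, \cite{BX}, study the law
of fractional logarithms for $\beta$-corners. At cusps, universality is known for complex and
real Wigner-type matrices \cite{EKS,CEKS}. To our knowledge, no cusp process has been
constructed for general $\beta$, and the edge of the $\beta$-corners process with a general
top row has not been treated either.

The proof has two parts. We first show that the particles are rigid, by following the Cauchy
transform along straight lines. This is the method of characteristics used for Dyson Brownian
motion by Huang and Landon, \cite{HL}, and the exclusion of outliers by a moving barrier
follows an idea of Adhikari and Huang, \cite{AH}. We then drive two patterns with the same
weights and show that they merge. Couplings of this kind go back to \cite{BEYY}, and were used
at edges and cusps in \cite{LY,CEKS,HZ}. Two features of the present argument allow it to
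reach the cusp for all $\beta$. One step of (\ref{eqStep}) is an $\ell^1$ contraction whose
loss can be computed exactly (Lemma \ref{lemContr}), so no level repulsion is needed. Also,
all estimates are uniform in the size of a step. This lets us compare systems with very
different numbers of particles, which is how the limit is shown to exist.

The rest of this section introduces the limit processes and the edge, states the main result,
and gives examples. Section \ref{secM} places the patterns in a class of Markov chains.
Section \ref{secP} proves the theorems, with the estimates deferred to Section \ref{secC}.
Section \ref{secD} treats Dyson Brownian motion with general initial data.

\subsection{Dyson Brownian motion and its scaling limits}

Consider the system
\begin{equation}\label{eqDBM}
dY_i=\sqrt{2/\beta}\,dB_i+\sum_{j\ne i}\frac{dt}{Y_i-Y_j},\qquad Y_1\ge\dots\ge Y_n .
\end{equation}
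C\'epa and L\'epingle, \cite{CL}, proved that it has a unique strong solution for every
$\beta>0$ and every weakly ordered initial condition.

We say that processes indexed by a label $j$ and a time $t$ \emph{converge} if they converge
weakly in $C([-t_0,t_0],\R^J)$, for every $t_0>0$ and every finite set of labels $J$.

\begin{thm}\label{thLim}
Fix $\beta>0$, and let $n\to\infty$ through even integers.
\begin{enumerate}
\item If all particles start at $0$, then $\big(Y_j(n^{1/3}+t)-2n^{2/3}-n^{1/3}t\big)_{j\ge1}$
converges to a process $\cA^\beta$.
\item If half of the particles start at each of $\pm n^{3/4}$, then
$\big(Y_{n/2+j}(n^{1/2}+t)\big)_{j\in\Z}$ converges to a process $\cP^\beta$. For each $t$,
almost surely,
$$\cP^\beta_j(t)\sim-8\sgn(j)\Big(\frac{\pi|j|}{6\sqrt3}\Big)^{3/4}\quad\text{as }|j|\to\infty.$$
\end{enumerate}
\end{thm}

Part (1) is known. The process $\cA^\beta_j(t)+t^2/4$ is the Airy$_\beta$ line ensemble of
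\cite{GXZ,HZ}, up to a choice of units, and $\cA_1^\beta(0)$ has the Tracy--Widom$_\beta$ law
of \cite{RRV}. We call $\cP^\beta$ the \emph{Pearcey$_\beta$ process}. For $\beta=2$ the system
in part (2) is the GUE with an external source, so the points of $\cP^2$ form the classical
Pearcey process \cite{BH,BK,TW}, again up to units. These identifications are not used in the
proofs.

\subsection{The edge of the liquid region}

Let $G_\mu(\omega):=\int(\omega-x)^{-1}\mu[dx]$ and $F_\mu:=1/G_\mu$. After a change of
variable, the bulk found in \cite{Met} is the set of $c$ for which
$\omega-(1-\alpha)F_\mu(\omega)=c$ has a non-real solution $\omega$. The edge is the curve on
which this equation has a multiple real solution outside the support of $\mu$:
\begin{equation}\label{eqEdge}
c=\omega-\frac{F_\mu(\omega)}{F_\mu'(\omega)},\qquad\alpha=1-\frac1{F_\mu'(\omega)} .
\end{equation}
If $\mu$ is compactly supported and is not a point mass, then
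$F_\mu(\omega)=\omega-\int x\,\mu[dx]-\int(\omega-x)^{-1}\sigma[dx]$ for a finite measure
$\sigma\ne0$. Hence $F_\mu'>1$ and $F_\mu'''>0$ at real $\omega$ outside the support with
$G_\mu(\omega)\neq0$. So there are only two cases. The curve (\ref{eqEdge}) is smooth where
$F_\mu''\ne0$, and it has an ordinary cusp where $F_\mu''=0$.

\subsection{Statement of the main result}\label{secR}

\begin{hyp}\label{hypTop}
The rows $x^{(n)}$ lie in a fixed bounded interval, and their empirical distributions converge
weakly to a measure $\mu$ which is not a point mass. The point $\omega_*\in\R$ has a
neighbourhood which contains no $x_j^{(n)}$ for all large $n$, and $G_\mu(\omega_*)\ne0$.
\end{hyp}

One expects some condition near $\omega_*$ to be needed, since already for $\beta=2$ a single
well placed spike can change an edge limit \cite{BBP}.

Let $G_n$ be the Cauchy transform of the empirical distribution of $x^{(n)}$, and
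$F_n:=1/G_n$. Reflecting the top row if necessary, assume $F_\mu''(\omega_*)\le0$.
\begin{itemize}
\item If $F_\mu''(\omega_*)<0$, set $\kappa:=2$, and let $\omega_n\to\omega_*$ be any real
sequence.
\item If $F_\mu''(\omega_*)=0$, set $\kappa:=3$, and let $\omega_n$ be the unique zero of
$F_n''$ near $\omega_*$.
\end{itemize}
Write $f_i:=F_n^{(i)}(\omega_n)$, and define
$$
d_n:=\Big\lfloor\frac n{f_1}\Big\rfloor,\qquad
s_n:=\Big(\frac{|f_\kappa|\,f_0^{2\kappa}}{\kappa!\,f_1^{\kappa+1}\,n^\kappa}\Big)^{1/(\kappa+1)},
\qquad\tau_n:=\Big(\frac{f_0}{ns_n}\Big)^2 .
$$
Put $p_n(k):=\#\{i:x_i^{(n)}>\omega_n\}-k1_{f_0<0}$. The rescaled pattern is
\begin{equation}\label{eqResc}
y_j^{(n)}\big((k-d_n)\tau_n\big):=
\frac1{s_n}\Big(\lambda^{(n-k)}_{p_n(k)+j}-\omega_n+\frac{kf_0}n\Big),
\end{equation}
interpolated linearly in time.

\begin{thm}\label{thMain}
Assume Hypotheses \ref{hypW} and \ref{hypTop}.
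\begin{enumerate}
\item If $\kappa=2$, then $(y_j^{(n)})_{j\ge1}$ converges to $\cA^\beta$. The particles with
labels $j\le0$, if there are any, tend to $+\infty$ in probability.
\item If $\kappa=3$, then $(y_j^{(n)})_{j\in\Z}$ converges to $\cP^\beta$.
\end{enumerate}
\end{thm}

Thus the limit lives on $n^{2/3}$ levels and a length $n^{-2/3}$ at a smooth point, and on
$n^{1/2}$ levels and a length $n^{-3/4}$ at a cusp. Interior edges are included, and the index
of each particle is identified exactly. We do not treat the bulk, nor boundary points of the
liquid region at which $\omega$ meets the support of $\mu$.

\subsection{Examples}

\subsubsection{The largest particle}
Suppose that $x_1^{(n)}$ tends to the right end $b$ of the support of $\mu$. On $(b,\infty)$
we have $F_\mu''<0$, and $F_\mu'$ decreases to $1$. Suppose that $q_n/n\to\alpha\in(0,1)$ and
$(1-\alpha)F_\mu'(b+)>1$, and choose $\omega_n$ so that $f_1=n/(n-q_n)$. Then
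$$s_n^{-1}\big(\lambda_1^{(q_n)}-\omega_n+f_0/f_1\big)$$
converges to the Tracy--Widom$_\beta$ law. For the semicircle distribution every $\alpha$ is
allowed, the edge is at $2\sqrt\alpha$, and $s_n\sim\alpha^{-1/6}n^{-2/3}$.

\subsubsection{A measure with three atoms}
Here $G_\mu$ has two real zeros. Between them $F_\mu'$ is strictly convex, and it blows up at
both. Its minimiser gives a cusp unless it coincides with the middle atom, as it does in the
symmetric example of \cite{Met}. For instance, take
$F_\mu(\omega)=\omega-\gamma-\omega/(\omega^2-1)$ with $\gamma\ne0$, and top rows supported on
the three atoms. Then $\omega_*=0$ gives a cusp at $(c,\alpha)=(\gamma/2,1/2)$, with
$s_n\sim\frac12|\gamma|^{3/2}n^{-3/4}$.

\section{Markov structure of Gelfand--Tsetlin patterns}\label{secM}

We allow a constant term in (\ref{eqStep}), and we follow the particles in a moving frame.

\begin{definition}
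A \emph{chain} is specified by real numbers $g\ne0$ and $h$ with $gh\ge0$, a starting time
$-T_0\in\tau\Z$ where $\tau:=g^{-2}$, and a finite configuration $y(-T_0)$ labelled in weakly
decreasing order by consecutive integers. Let $w_{j,t}$, for $j\in\Z$ and $t\in\tau\Z$, be
independent copies of $w$, and put
$$
m_t(z):=h+\sum_j\frac1{z-y_j(t)},\qquad S_t(z):=h+\sum_j\frac{w_{j,t}}{z-y_j(t)} .
$$
Label the zeros $\xi_j$ of $S_t(z)\prod_j(z-y_j(t))$ so that $\xi_j\in[y_{j+1}(t),y_j(t)]$ if
$g>0$, and $\xi_j\in[y_j(t),y_{j-1}(t)]$ if $g<0$. Then $y_j(t+\tau):=\xi_j+1/g$.
\end{definition}

Labels which are too small to be in use are placed at $+\infty$, and those which are too large
at $-\infty$. When $h=0$ one label goes out of use in each step. Times of a chain belong to
$\tau\Z$, and we interpolate linearly when speaking of convergence.

Let $\cN_t(x):=\max\{j:y_j(t)>x\}$, and for $\im z>0$ let
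$$\Lambda_t(z):=h\im z+\int\frac{\im z}{|z-x|^2}\,\cN_t(x)\,dx .$$
This is the imaginary part of a primitive of $m_t$. From the definition, for all but finitely
many real $x$ and all $z$ with $\im z>0$,
\begin{align}
\cN_{t+\tau}(x+1/g)&=\cN_t(x)-\sgn(g)\,1_{S_t(x)/g<0},\label{eqN}\\
\Lambda_{t+\tau}(z+1/g)&=\Lambda_t(z)+\arg(S_t(z)/g),\label{eqLam}\\
m_{t+\tau}(z+1/g)&=m_t(z)+S_t'(z)/S_t(z).\label{eqm}
\end{align}
Here $\arg\in(-\pi,\pi)$, and (\ref{eqLam}) is the Poisson integral of (\ref{eqN}). Since the
weights are positive, $|S_t'(z)|\le|\im S_t(z)|/\im z$, and the same holds for $m_t$.

\begin{lem}\label{lemContr}
Consider one step from distinct points $y_j$, and put $c_i:=1/|S'(\xi_i)|$. There is a
$b\ge0$ such that
\begin{equation}\label{eqInvS}
\frac{\im(1/S(z))}{\im z}=b+\sum_i\frac{c_i}{|z-\xi_i|^2}.
\end{equation}
Moreover $\partial\xi_i/\partial y_j\ge0$, and for every $j$ and every set of labels $I$,
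\begin{equation}\label{eqLoss}
1-\sum_{i\in I}\frac{\partial\xi_i}{\partial y_j}
=w_j\Big(b+\sum_{i\notin I}\frac{c_i}{(\xi_i-y_j)^2}\Big).
\end{equation}
\end{lem}

\begin{proof}
The rational function $1/S$ maps the upper half plane into itself, so it equals
$bz+\sum_ic_i/(\xi_i-z)$ plus a real constant. This gives (\ref{eqInvS}). Its derivative at
$y_j$ is $1/w_j$, so $1=w_j\big(b+\sum_ic_i(\xi_i-y_j)^{-2}\big)$. Differentiating
$S(\xi_i)=0$ gives $\partial\xi_i/\partial y_j=w_jc_i(\xi_i-y_j)^{-2}$.
\end{proof}

To leading order, (\ref{eqm}) keeps $m_t$ constant along straight lines. We index these lines
by their velocity $v$. The constant value is
$$g_v:=\frac g{1-v/g},\qquad\text{so that}\qquad\frac1{g_v}=\frac1g-\tau v .$$

\begin{definition}\label{defType}
Fix $C_0\ge1$. A chain has \emph{type $(\kappa,L)$}, where $\kappa\in\{2,3\}$, if:
\begin{enumerate}
\item $|g|\ge2L$, $C_0^{-1}\le T_0/L^{\kappa-1}\le C_0$, and some particle survives until
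time $L^{1/2}$.
\item There is an analytic function $Z$ on $|v|<L$, real for real $v$, with
$|Z(v)-v^\kappa|\le C_0(1+|v|)^{\kappa+1}/L$, such that the lines
$$z_t(v):=Z(v)+tv$$
satisfy $m_{-T_0}(z_{-T_0}(v))=g_v$ for $|v|<L$.
\item $y_1(-T_0)<z_{-T_0}(0)<y_0(-T_0)$.
\end{enumerate}
\end{definition}

By (2), no initial particle lies in $\{z_{-T_0}(v):-L<v<L\}$.

\begin{lem}\label{lemType}
Under Hypothesis \ref{hypTop}, the process (\ref{eqResc}) is a chain of type
$(\kappa,cn^{1/(\kappa+1)})$ for all large $n$, with $c>0$ and $C_0$ independent of $n$.
\end{lem}

\begin{proof}
It is a chain with $h=0$, $g=ns_n/f_0$, $\tau=\tau_n$ and $T_0=d_n\tau_n$. Both $|g|$ and
$ns_n$ are of order $n^{1/(\kappa+1)}$, which gives (1) for small $c$. Since $F_n\to F_\mu$
uniformly in a complex neighbourhood of $\omega_*$, the equation
$F_n(\omega_n+\Omega)=f_0+\phi$ has an analytic solution
$$
\Omega(\phi)=\frac\phi{f_1}-\frac{f_\kappa}{\kappa!\,f_1^{\kappa+1}}\,\phi^\kappa
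+O(|\phi|^{\kappa+1})
$$
on a disc independent of $n$. We have $m_{-T_0}(\Omega(\phi)/s_n)=g_v$ exactly when
$\phi=-f_0^2v/(ns_n)$. So we take $Z(v):=\Omega(\phi)/s_n+T_0v$. Its linear coefficient is
$O(\tau)$, the coefficient of $v^\kappa$ is $1$ by the choice of $s_n$, and the remainder is
$O(|v|^{\kappa+1}n^{-1/(\kappa+1)})$. Condition (3) is the definition of $p_n(0)$.
\end{proof}

For even $n$, put $\ell:=n^{1/(\kappa+1)}$. For $|g|\ge\ell^3$, define a \emph{reference
chain} $\Ref(n,g)$ with $T_0:=\tau\lfloor\ell^{\kappa-1}/\tau\rfloor$ as follows. If
$\kappa=2$, start $n$ particles at $-\ell^2$ and take $h:=g-\ell$. If $\kappa=3$, start $n/2$
particles at each of $\pm\ell^3$ and take $h:=g$. Label the particles as in (3). The equation
$m_{-T_0}(\omega)=g+u$ has the respective solutions
$$
\omega=-\ell u+\frac{u^2}{1+u/\ell},\qquad
\omega=\ell^4\,\frac{1-\sqrt{1+4u^2/\ell^2}}{2u}=-\ell^2u+u^3+O(|u|^5/\ell^2).
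$$
Substituting $u=g_v-g=v+O(|v|^2/\ell^3)$ shows that $\Ref(n,g)$ has type $(\kappa,\ell/4)$ for
large $n$, with an absolute constant $C_0$.

\begin{lem}\label{lemDBM}
Fix a configuration of $n$ particles and $u\in\R$. Let $|g|\to\infty$ with $h=g-u$ and
$T_0\to T_\infty$. Then the chain converges to $Y(T_\infty+t)-u(T_\infty+t)$, where $Y$ solves
(\ref{eqDBM}) from that configuration.
\end{lem}

\begin{proof}
Since $1/g-1/h=-u\tau+O(|g|^{-3})$ and $h/g\to1$, it suffices to treat $u=0$. The coefficients
of the new characteristic polynomial are polynomials in $y$, the weights and $1/h$, and they
are homogeneous in $(y,1/h)$. So the transition operator preserves the finite dimensional
space of symmetric polynomials of degree at most $r$, and acts on it as a polynomial in $1/h$.
For distinct $y_j$,
$$
\xi_i+\frac1h=y_i-\frac{w_i-1}h+\frac{w_i}{h^2}\sum_{j\ne i}\frac{w_j}{y_i-y_j}+O(h^{-3}).
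$$
Hence this operator is $1+\tau\mathcal L+O(h^{-3})$, where
$\mathcal L=\beta^{-1}\sum_i\partial_i^2+\sum_{i\ne j}(y_i-y_j)^{-1}\partial_i$ is the generator
of (\ref{eqDBM}). Therefore joint moments of symmetric polynomials, at finitely many times,
converge to those of $Y$. These determine the law, because $|Y|$ is a multiple of a Bessel
process and so has Gaussian tails.

The increments of the coefficients have conditional mean $O(\tau)$ and size $O(\tau^{1/2})$, up
to polynomial factors with bounded moments. Burkholder's inequality bounds the fourth moment
of their increment over a time $s\le1$ by $Cs^2$. This gives tightness, as the ordered roots
depend continuously on the coefficients.
\end{proof}

In particular, as $|g|\to\infty$, $\Ref(n,g)$ converges to the process in part $\kappa-1$ of
Theorem \ref{thLim}. We denote that process by $\Ref(n,\infty)$.

\section{Proof of Theorems \ref{thLim} and \ref{thMain}}\label{secP}

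From now on, constants $c,C$ depend on $C_0$ and the law of $w$, but never on $g$. Given a
large number $T$, put $K_1:=T^{3/5}$ and $K_2:=T^{36}$, and for $r=1,2$ let
$$
I_r:=\{j:1\le j\le K_r\}\ \text{ if }\kappa=2,\qquad
I_r:=\{j:|j|\le K_r\}\ \text{ if }\kappa=3 .
$$
The theorems follow from the next result, which is proved in Section \ref{secC}.

\begin{prop}\label{prCouple}
Let $y$ and $\tilde y$ be chains of types $(\kappa,L)$ and $(\kappa,\tilde L)$, with the same
value of $g$ and the same weights $w_{j,t}$. Suppose that $L,\tilde L\in[T^{200},T^{2000}]$ and
that $T$ is large. Then with probability at least $1-T^{-1}$,
$$
|y_j(t)-\tilde y_j(t)|\le2T^{-1/50}\qquad\text{for all }j\in I_2,\ t\in[-T/2,T].
$$
\end{prop}

\begin{proof}[Proof of Theorems \ref{thLim} and \ref{thMain}]
Fix $J$ and $t_0$. Let $\mathsf d$ be the Prokhorov distance between laws on
$C([-t_0,t_0],\R^J)$ with the maximum norm. Taking $T=L^{1/200}$ in Proposition
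\ref{prCouple}, two chains with the same $g$ and with $L\le\tilde L\le L^{10}$ are at distance
at most $2L^{-1/10000}$ when $L$ is large.

Let $n\le n'$ be large and even, and suppose that $\Ref(n',g)$ is defined. Passing from $n$ to
$n'$ through $n^2,n^4,\dots$ and summing the errors gives
\begin{equation}\label{eqCauchy}
\mathsf d\big(\Ref(n,g),\Ref(n',g)\big)\le Cn^{-c}.
\end{equation}
By Lemma \ref{lemDBM} the same holds for $g=\infty$. So the laws of $\Ref(n,\infty)$ form a
Cauchy sequence, which proves the convergence in Theorem \ref{thLim}. The limit depends only
on $\kappa$ and $\beta$.

Now consider any sequence of chains of type $(\kappa,L)$, with $L\to\infty$ and $C_0$ fixed.
Choose an even $n'$ with $(n')^{1/(\kappa+1)}\asymp L^{1/4}$. Then $\Ref(n',g)$ is defined, and
it is within distance $CL^{-c}$ of the chain. For fixed $n$, (\ref{eqCauchy}) therefore puts
the chain within distance $CL^{-c}+Cn^{-c}$ of $\Ref(n,g)$. Let $L\to\infty$, which forces
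$|g|\to\infty$, and then let $n\to\infty$. We conclude:
\begin{equation}\label{eqUniv}
\text{chains of type $(\kappa,L)$ converge to $\cA^\beta$ or $\cP^\beta$ as $L\to\infty$,}
\end{equation}
according as $\kappa=2$ or $3$. With Lemma \ref{lemType} this gives Theorem \ref{thMain}. The
statement about labels $j\le0$ is contained in Lemma \ref{lemRig}(3).

It remains to find the asymptotics of $\cP^\beta_j(t)$. Given $T$, choose $n$ with
$T^{200}\le\ell/4\le2T^{200}$. The proof of (\ref{eqCauchy}) applies with $J=I_2$, and gives the
bound $CT^{-1/50}$. Combining it with (\ref{eqR1}) below,
$$
\PP\Big[\max_{j\in I_2\setminus I_1}|\cP_j^\beta(t)-\gamma_j(t)|>CT^{-1/50}\Big]\le CT^{-1/50},
$$
where $\gamma_j(t)$ is defined after (\ref{eqProf}). The Borel--Cantelli lemma along $T=2^r$
shows that $\cP^\beta_j(t)-\gamma_j(t)\to0$. The stated asymptotics of $\gamma_j(t)$ follow from
(\ref{eqProf}).
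\end{proof}

\subsection{Calculations}\label{secC}

An event holds \emph{with overwhelming probability} if its complement has probability at most
$C_AL^{-A}$ for every $A$, uniformly over chains of type $(\kappa,L)$. Recall that uniformity
in $g$ is essential, since the number of steps is not bounded in terms of $L$.

\subsubsection{Estimates along a line}

\begin{lem}\label{lemChar}
Fix $\epsilon>0$ and a chain of type $(\kappa,L)$. Let $|v|\le L^{1/10}$ and
$\nu:=-\im v>0$. Write $z_t:=z_t(v)$, $\eta_t:=\im z_t$ and $\zeta_t:=z_t-1/g_v$. Let
$t_*\le L^{1/2}$ be a time with $\eta_*:=\eta_{t_*}\ge L^{-1/5}$. Let $D_t\ge\eta_t$ be
deterministic, and let $\sigma$ be the minimum of $t_*$ and the first time at which a particle
is at distance less than $D_t$ from $z_t$. Suppose that
$$
L^\epsilon(Q+\sqrt Q)\le B\le\min\{L^{1/10},\nu\eta_*/2\},\qquad
Q:=L^{-1/3}+\sum_{t<t_*}\frac{\tau\nu}{D_t}.
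$$
Then with overwhelming probability:
\begin{enumerate}
\item $\eta_t|m_t(z_t)-g_v|\le B$ for all $t\le\sigma$.
\item $\big|\Lambda_t(z_t)-\im\int_0^vg_u\,z_t'(u)\,du\big|\le L^\epsilon(1+B)$ for all
$t\le\sigma$.
\item $|S_t(\zeta_t)-g|\le|g|/2$ for all $t<\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $z_{t+\tau}=\zeta_t+1/g$ and $\eta_{t+\tau}=\eta_t-\tau\nu$. Also $|g_v|\sim|g|$,
$|\im g_v|=\tau\nu|g_v|^2$, and
\begin{equation}\label{eqSums}
\sum_{t<t_*}\frac{\tau\nu}{\eta_t}\le C\log L,\qquad
\sum_{t<t_*}\frac{\tau\nu}{\eta_t^2}\le\frac1{\eta_*}.
\end{equation}
Put $\delta_t:=m_t(z_t)-g_v$, so that $\delta_{-T_0}=0$. Let $\sigma'$ be the minimum of
$\sigma$ and the first time at which (1) fails. All increments below are set to zero from time
$\sigma'$ on.

Fix $t<\sigma'$ and $p\geq2$, and let $\|\cdot\|$ be the $L^p$ norm conditional on the past.
Abbreviate $\eta=\eta_t$ and $D=D_t$. Write $m,m',S,S'$ for the values of $m_t,S_t$ and their
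derivatives at $\zeta_t$, and put $X:=S-m$ and $X':=S'-m'$. Since $|\delta_t|\le\nu/2$, we have
$\sum_j|z_t-y_j|^{-2}\le2\nu/\eta$. Since $|z_t-\zeta_t|\le2/|g|\ll\eta$, distances to the
particles change by a factor $1+o(1)$ between $z_t$ and $\zeta_t$. On that segment, therefore,
$|m_t'|\le C\nu/\eta$ and $|m_t''|\le C\nu/(\eta D)$. The Marcinkiewicz--Zygmund inequality and
$|\delta_t|^2\le B\nu/\eta$ give
\begin{equation}\label{eqMom}
\|X\|+D\|X'\|\le C\sqrt{\frac\nu\eta},\qquad\|S'\|\le\frac{C\nu}\eta,\qquad
\|S-g_v\|\le C\sqrt{\frac{(1+B)\nu}\eta}.
\end{equation}

By (\ref{eqm}) and Taylor's formula,
$\delta_{t+\tau}=\delta_t+S'/S-m'/g_v+O(\tau\nu/(\eta D))$. Insert the identity
$$
\frac{S'}S=\frac{S'}{g_v}-\frac{S'(S-g_v)}{g_v^2}+\frac{S'(S-g_v)^2}{g_v^3}
-\frac{S'}S\,\frac{(S-g_v)^3}{g_v^3}.
$$
This gives $\delta_{t+\tau}=(1+a_t)\delta_t+\Delta\cM_t+r_t$, where
$$
a_t:=-\frac{m'}{g_v^2},\qquad
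\Delta\cM_t:=\frac{X'}{g_v}-\frac{m'X+(m-g_v)X'}{g_v^2}.
$$
The $\Delta\cM_t$ are martingale differences. The remainder $r_t$ consists of the Taylor error,
the term $-XX'/g_v^2$, the term $-m'(m-m_t(z_t))/g_v^2$, and the last two terms of the
identity. By (\ref{eqMom}), the first two have norm at most $C\tau\nu/(\eta D)$. Using also
$|S'/S|\le C/\eta$ and the bounds on $\nu$, $\eta$ and $B$, the others have norm at most
$C\tau\nu L^{-1/2}/\eta^2$. Estimating $\Delta\cM_t$ by (\ref{eqMom}) as well, we obtain
$$
\eta_t\|r_t\|+\eta_t^2\|\Delta\cM_t\|^2\le C\tau\nu\Big(\frac1{D_t}+\frac{L^{-1/2}}{\eta_t}\Big).
$$
The right hand side sums to at most $CQ$. By Burkholder's inequality, the maximum of the
martingale $\sum\eta_{t+\tau}\Delta\cM_t$ has $L^p$ norm at most $C\sqrt Q$. As $1/\eta_t$ is
increasing, summation by parts gives the same bound for $\max_t\eta_t|\cM_t|$.

Next, $|m'|\le|\im m|/\eta_{t+\tau}$ implies
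$$
|a_t|\le\frac{\tau\nu}{\eta_{t+\tau}}+\theta_t,\qquad
\theta_t:=C\tau\,\frac{B+\nu/|g|}{\eta_t^2}.
$$
Thus $|1+a_t|\le e^{\theta_t}\eta_t/\eta_{t+\tau}$. By (\ref{eqSums}), $\sum\theta_t\le C$ and
$\sum|a_t|\le C\log L$. Solving the recursion for $\delta_t-\cM_t$ gives, for $t\le\sigma'$,
$$
\eta_t|\delta_t-\cM_t|\le C\sum_{s<t}\eta_s\big(|a_s||\cM_s|+|r_s|\big).
$$
So $\max_{t\le\sigma'}\eta_t|\delta_t|$ has $L^p$ norm at most $C(Q+\sqrt Q)\log L$. Since $p$ is
arbitrary, Markov's inequality gives (1), and $\sigma'=\sigma$, with overwhelming probability.

For (2), note that
$\arg(S/g)=\arg(g_v/g)+\im\big((S-g_v)/g_v\big)+O(\tau|S-g_v|^2)$. This is Taylor's formula when
$|S-g_v|\le|g|/4$, and is trivial otherwise. Also
$\Lambda_t(\zeta_t)-\Lambda_t(z_t)=-\im(m/g_v)+O(\tau\nu/\eta)$. Hence (\ref{eqLam}) gives
$$
\Lambda_{t+\tau}(z_{t+\tau})-\Lambda_t(z_t)
=\arg\frac{g_v}g+\im\frac X{g_v}+O\Big(\frac{\tau\nu}\eta+\tau|S-g_v|^2\Big).
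$$
By Burkholder's inequality, (\ref{eqSums}) and (\ref{eqMom}), the maximal partial sum of the
last two terms has $L^p$ norm at most $C(1+B)\log L$. The main term
$$\Lambda_{-T_0}(z_{-T_0}(v))+\tau^{-1}(t+T_0)\arg(g_v/g)$$
is the imaginary part of an analytic function of $v$. Since $\partial_vg_v=\tau g_v^2$, the
derivative of this function is $g_vz_t'(v)$. The main term tends to $0$ as $v\to0$, by
Definition \ref{defType}(3). This proves (2).

Finally, by (\ref{eqMom}), (3) fails at a given time $t<\sigma'$ with probability at most
$C(L^{1/5}/|g|)^p$. There are at most $CL^2g^2$ times, and $|g|\ge L$.
\end{proof}

For the rest of the section, $T^{200}\le L\le T^{2000}$. The next lemma says that the real
lines in a gap are not crossed.

\begin{lem}\label{lemGap}
Let $|t_1|\le T$, $v_0\in\R$, $\Delta\in[1,T^{14}]$ and $\rho>0$. Suppose that
$|v_0|+2\rho\le T^{13}$, that $\rho^2\Delta\ge T^{1/2}$, and that
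$$|Z'(v)+t_1+\Delta|\le\Delta/4\qquad\text{for all complex $v$ with }|v-v_0|\le2\rho .$$
Then with overwhelming probability, $y_1(t)<z_t(v_0)<y_0(t)$ for all $t\le t_1$.
\end{lem}

\begin{proof}
Put $\Delta_t:=\Delta+t_1-t$. For $v,v'$ in the disc and $t\le t_1$,
\begin{equation}\label{eqLin}
|z_t(v)-z_t(v')+\Delta_t(v-v')|\le\tfrac14\Delta_t|v-v'| .
\end{equation}
Define
$$
\rho_t:=\rho\Big(1+\frac{\log(\Delta_t/\Delta)}{8\log L}\Big)\le\frac{11}8\rho,\qquad
U_t:=\{z_t(a):a\in\R,\ |a-v_0|\le\rho_t\}.
$$
Let $\sigma_0$ be the first time at which $U_t$ contains a particle. Then $\sigma_0>-T_0$.

Fix a time $s\le t_1$ and a real $a$ with $|a-v_0|\le\rho_s$. Put $\nu:=\Delta_s^{-1/2}/10$ and
$v:=a-i\nu$, and note that $c/L\le\nu\le T^{-1/4}\rho$. By (\ref{eqLin}),
$\eta_t\in[\frac34,\frac54]\nu\Delta_t$ and $|z_t(v)-z_t(a)|\le\frac53\eta_t$. If $t\le s$ and
$t<\sigma_0$, every particle is at distance at least $\frac34\Delta_t(\rho_t-\rho_s)$ from
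$z_t(a)$. Its distance from $z_t(v)$ is then at least
$$D_t:=\max\big\{\eta_t,\tfrac14\Delta_t(\rho_t-\rho_s)\big\}.$$
Comparing with an integral in the variable $u=\log(\Delta_t/\Delta_s)$,
$$
\sum_{t<s}\frac{\tau\nu}{D_t}\le C\int_0^{3\log L}\frac{\nu\,du}{\nu+\rho u/\log L}
\le\frac{C\nu}\rho\log^2L\le T^{-1/5}.
$$
So Lemma \ref{lemChar} applies with $t_*=s$, $B=10^{-3}$ and a small $\epsilon$. For
$t\le\sigma_0$ with $s-L^{-3}\le t\le s$, it gives $\eta_t|\im m_t(z_t(v))|<1/25$. Thus no
particle lies within $5\eta_t$ of $z_t(v)$.

Apply this to polynomially many pairs $(s,a)$. Choose the times $s$ so that every time
$t\le t_1$ has one in $[t,t+L^{-3}]$. For each $s$, let $a$ run through an $L^{-3}$-net which
includes $v_0$. Then every point of $U_t$ is within $2\eta_t$ of one of the points $z_t(v)$.
Hence $\sigma_0>t_1$ with overwhelming probability.

It remains to exclude a jump across $U_t$. Given $t<t_1$, take the line with $a=v_0$ and
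$s\in[t+\tau,t+\tau+L^{-3}]$, and consider the real segment with centre $\re\zeta_t$ and
half-length $\im\zeta_t$. Since $\nu\ll\rho$, this segment lies in $U_t$, and its translate by
$1/g$ lies in $U_{t+\tau}$. So $S_t$ has neither poles nor zeros on it. If $S_t/g$ were negative
there, then $|\arg(S_t(\zeta_t)/g)|\ge\pi/2$, because the segment has harmonic measure $1/2$
from $\zeta_t$. This contradicts Lemma \ref{lemChar}(3). By (\ref{eqN}), the value of
$\cN_{t+\tau}$ on $U_{t+\tau}$ equals that of $\cN_t$ on $U_t$. Initially this value is $0$.
\end{proof}

\subsubsection{Rigidity}

For $\im z>0$, the equation $v^\kappa+tv=z$ has no real root. Letting $z\to\infty$ shows that it
has exactly one root $v_t(z)$ in the lower half plane. The function $v_t$ is analytic, extends
continuously to $\R$, and satisfies $|v_t(z)|\le C(|z|^{1/\kappa}+|t|^{1/(\kappa-1)})$. So
$-\im v_t$ is the Poisson integral of its boundary values $\pi\varrho_t$. A primitive of $v_t$ is
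$$\bar L_t:=\frac\kappa{\kappa+1}v_t^{\kappa+1}+\frac t2v_t^2 .$$
Put $\bar\cN_t(x):=\pi^{-1}\im\bar L_t(x)$, so that $\bar\cN_t'=-\varrho_t$. This function vanishes
where $v_t(x)$ is real. Where $v_t(x)=a-i\nu$ with $\nu=\pi\varrho_t(x)>0$, separating real and
imaginary parts gives
\begin{equation}\label{eqProf}
\begin{array}{llll}
\kappa=2:&a=-t/2,&x=-t^2/4-\nu^2,&\pi\bar\cN_t(x)=\frac23\nu^3,\\[3pt]
\kappa=3:&\nu^2=3a^2+t,&x=-2a(a^2+\nu^2),&\pi\bar\cN_t(x)=2a\nu^3 .
\end{array}
\end{equation}
Define $\gamma_j(t)$ by $\bar\cN_t(\gamma_j(t))=j$, for $j\ge1$ if $\kappa=2$ and for $j\ne0$ if
$\kappa=3$. The support of $\varrho_t$ has the single edge $-t^2/4$ if $\kappa=2$. If $\kappa=3$
and $t<0$, it has the two edges $\pm e_t$, where $e_t:=2(|t|/3)^{3/2}$. We record three
consequences, for $|t|\le T$.
\begin{itemize}
\item[(P1)] If $|\bar\cN_t(x)|\ge K_1/2$, then $\varrho_t(x)\ge cT^{1/30}$. For $\kappa=3$ this
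follows from $|a|\le\nu+T^{1/2}$.
\item[(P2)] If $|x|\ge T^2$, and $x<0$ when $\kappa=2$, then
$|\bar\cN_t(x)|\asymp|x|^{(\kappa+1)/\kappa}$. If $|z|\ge T^6$ and $\im z\ge|\re z|$, then
$|\im v_t(z)|\asymp|z|^{1/\kappa}$.
\item[(P3)] Let $t\le-T/2$, let $e$ be an edge, and put $A:=T^{(\kappa-2)/2}$. Then
$|\im v_t(e+i\eta)|\asymp(\eta/A)^{1/2}$ for $T\le\eta\le T^{5/4}$. Moreover
$|\bar\cN_t|\ge cT^{5/4}$ at the point of the support at distance $T$ from $e$.
\end{itemize}
For $\kappa=3$, the first claim of (P3) comes from $z-e=3v_e(v-v_e)^2+(v-v_e)^3$, where
$v_e:=v_t(e)$ satisfies $|v_e|\asymp T^{1/2}$.

\begin{lem}\label{lemRig}
Put $M:=T^{1/100}$. With overwhelming probability, the following hold for all $|t|\le T$.
\begin{enumerate}
\item $|m_t(z)-g-v_t(z)|\le M/\im z$ whenever $|z|\le T^{30}$ and $\im z\,|\im v_t(z)|\ge M$.
\item $|\cN_t(x)-\bar\cN_t(x)|\le CM$ whenever $|x|\le T^{29}$.
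\item If $\kappa=2$, then $y_1(t)\le-t^2/4+T$ and $y_0(t)\ge T^{24}$. If $\kappa=3$ and
$t\le-T/2$, then $y_1(t)\le-e_t+T$ and $y_0(t)\ge e_t-T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ run through an $L^{-1}$-net of $\{|v|\le T^{16},\ \im v<0\}$. For each $v$, let $t_*$ be
the last time in $[-T,T]$ with $\nu\eta_{t_*}\ge M/2$, if there is one. Apply Lemma
\ref{lemChar} with $D_t=\eta_t$, $B=M^{1/3}$ and a small $\epsilon$. Here $Q\le C\log L$ and
$\sigma=t_*$.

Given $(t,z)$ as in (1), choose a net point $v$ within $L^{-1}$ of $v_t(z)$. Then
$$
z_t(v)-z,\qquad g_v-g-v_t(z),\qquad\int_0^v(g_u-g)z_t'(u)\,du-\bar L_t(z)
$$
are all $O(T^{-100})$. Since $\im z\ge T^{-16}$ and $|m_t'|\le|\im m_t|/\im z$, Lemma
\ref{lemChar}(1) gives (1).

For (2), use the elementary inequality
$$
\Big|\pi1_{y>x}-\arg(x-y+i\eta)+\eta\re\frac1{x-y+i\eta}\Big|
\le\frac{C\eta^2}{(x-y)^2+\eta^2}.
$$
Summing over the particles gives, for $z=x+i\eta$,
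\begin{equation}\label{eqCount}
\pi\cN_t(x)=\Lambda_t(z)-\eta\re m_t(z)+O\big(\eta|\im m_t(z)|\big).
\end{equation}
Integrating against $\varrho_t$ gives the same relation between $\bar\cN_t$, $\im\bar L_t$ and
$v_t$. Given $|x|\le2T^{29}$, choose $\eta$ with $\eta|\im v_t(x+i\eta)|=M$. By (P2), this is
possible with $|z|\le T^{30}$. Choose $v$ as above, and write $z_t(v)=x'+i\eta'$. Lemma
\ref{lemChar} gives
$$
\Lambda_t(z_t(v))=g\eta'+\im\bar L_t(z)+O(M),\qquad
\eta'm_t(z_t(v))=g\eta'+\eta v_t(z)+O(M).
$$
The terms $g\eta'$ cancel in (\ref{eqCount}), so $\cN_t(x')=\bar\cN_t(x)+O(M)$. Since
$x'=x+O(T^{-100})$, $\varrho_t\le T^{16}$, and $\cN_t$ is monotone, (2) follows.

For (3), apply Lemma \ref{lemGap} to $O(T)$ times $t_1$, spaced at most $1$ apart, and use it at
the times $t\in[t_1-1,t_1]$. In each case take $\Delta:=-(\kappa v_0^{\kappa-1}+t_1)$. For
$\kappa=2$, take $\rho=\Delta/20$, with $v_0=-(t_1+T^{1/2})/2$ for the bound on $y_1$ and
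$v_0=-2T^{12}$ for the bound on $y_0$. For $\kappa=3$, take $\rho=T^{1/5}/20$ and
$v_0=\pm(\sqrt{|t_1|/3}-T^{1/5})$. Then $\Delta\asymp T^{7/10}$ and
$z_t(v_0)=\mp e_t+O(T^{9/10})$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prCouple}}

Put $\varepsilon:=T^{-1/50}$ and $R:=T^2$. Call a time $t\in[-T,T]$ \emph{good} if the
conclusions of Lemma \ref{lemRig} hold at $t$ for both chains. In Steps 1--4 we condition on the
past up to a good time, and omit that time from the notation. Statements made for $y$ also hold
for $\tilde y$.

\smallskip
\emph{Step 1: positions.} Lemma \ref{lemRig}(2) and (P2) give $|y_j|\le T^{29}$ and
$|\bar\cN(y_j)-j|\le CM$ for $j\in I_2\setminus I_1$. By (P1),
\begin{equation}\label{eqR1}
|y_j-\gamma_j|\le CMT^{-1/30}\le\varepsilon/2,\qquad j\in I_2\setminus I_1 .
\end{equation}
Lemma \ref{lemRig}(2),(3) and (P2) also give
\begin{equation}\label{eqR2}
|y_j|\le R\ \ (j\in I_1),\qquad|y_j|\ge cT^{24}\ \ (j\notin I_2),\qquad
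\#\{j:|y_j|\le4R\}\le CT^3 .
\end{equation}
If $t\le-T/2$, then by (P3) each $y_j$ with $j\in I_1$ is within $T$ of an edge. This edge
depends only on $j$, so it is the same for both chains.

\smallskip
\emph{Step 2: the distant particles.} Define
$$
H(z):=h+\sum_{j\notin I_2}\frac{w_j}{z-y_j},\qquad
\delta:=\sup_{|x|,|x'|\le3R}|H(x)-\tilde H(x')|,
$$
where $\tilde H$ is the same function for $\tilde y$. By (\ref{eqR2}) and Lemma \ref{lemRig}(1)
at $iT^{24}$, we have $\sum_{j\notin I_2}y_j^{-2}\le CT^{-12}$. Put $z:=iT^6$. Then
$\sup_{|x|\le3R}|H(x)-H(z)|$ and $H(z)-\E H(z)$ are both $O(T^{-6})$ in every $L^p$. Moreover
$$\E H(z)=m(z)-\sum_{j\in I_2}\frac1{z-y_j}.$$
Lemma \ref{lemRig}(1) gives $|m(z)-\tilde m(z)|\le2MT^{-6}$. By Lemma \ref{lemRig}(2), any real
$x$ lies between $y_j$ and $\tilde y_j$ for at most $CM$ labels $j\in I_2$. So the sums over
$I_2$ for the two chains differ by at most $CM\int|z-x|^{-2}dx\le CMT^{-6}$. Therefore
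\begin{equation}\label{eqDelta}
\E\delta\le CMT^{-6}.
\end{equation}
The same formula shows that $\E H(z)=g+O(T^{37})$. Let $\cW$ be the event that
$$
\sum_{j\in I_2}w_j\le\frac{|g|}8,\qquad
\sup_{|x|\le3R}\max\big\{|H(x)-g|,|\tilde H(x)-g|\big\}\le\frac{|g|}8 .
$$
Its complement has probability at most $C_p(T^{37}/|g|)^p$ for every $p$.

On $\cW$, suppose that $|x|\le3R$ and that $x$ is at distance at least $1$ from all particles.
Then $S(x)$ has the sign of $g$. As $S$ decreases between its poles, it follows that
\begin{equation}\label{eqJump}
|\xi_j-y_j|\le2,\qquad j\in I_1 .
\end{equation}
This remains true if the particles with labels in $I_1$ are first moved within $[-R-1,R+1]$,
keeping the order.

\smallskip
\emph{Step 3: the effect of the distant particles.} Define
$$V:=\sum_{j\in I_1}(y_j-\tilde y_j-\varepsilon)_+ .$$
Put $\hat y_j:=\min\{y_j,\tilde y_j+\varepsilon\}$ for $j\in I_2$,and $\hat y_j:=y_j$ otherwise. By (\ref{eqR1}), $\hat y$ is an ordered configuration which
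agrees with $y$ outside $I_1$, and $\sum_j(y_j-\hat y_j)=V$. Let $\hat\xi$ be its zeros, for the
same weights and the same $h$ as $y$. We claim that on $\cW$,
\begin{equation}\label{eqSource}
\hat\xi_j-\tilde\xi_j-\varepsilon\le2\tau W\delta\quad(j\in I_1),\qquad\text{where }
W:=\sum_{l:\,|\tilde y_l+\varepsilon|\le3R}w_l .
\end{equation}
We may assume that $x_0:=\tilde\xi_j+\varepsilon$ is smaller than $x_1:=\hat\xi_j$. By
(\ref{eqJump}), both lie in $[-R-3,R+3]$. By interlacing, for each $l\in I_2$ the points
$\hat y_l\le\tilde y_l+\varepsilon$ lie on the same side of $[x_0,x_1]$. So the function
$$\Phi(x):=\sum_{l\in I_2}\frac{w_l}{x-\tilde y_l-\varepsilon}$$
decreases on this interval, with $\Phi(x_0)=-\tilde H(x_0-\varepsilon)$ and
$\Phi(x_1)\ge-H(x_1)$. In particular $\Phi(x_0)-\Phi(x_1)\le\delta$, and $|\Phi+g|\le|g|/8$
throughout the interval. The terms of $\Phi$ not counted in $W$ sum to at most $|g|/8$ in
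modulus, so the remaining terms sum to at least $3|g|/4$. The Cauchy--Schwarz inequality gives
$|\Phi'|\ge g^2/(2W)$, and (\ref{eqSource}) follows.

\smallskip
\emph{Step 4: contraction.} By Lemma \ref{lemContr}, $\xi_i\ge\hat\xi_i$ for all $i$, and
$\sum_{i\in I_1}(\xi_i-\hat\xi_i)\le V$. We claim that for $t\le-T/2$,
\begin{equation}\label{eqDecay}
\E\sum_{i\in I_1}(\xi_i-\hat\xi_i)\le(1-c\tau T^{-4/5})V .
\end{equation}
All of these quantities are continuous in the configurations, so we may assume that the points
are distinct. It suffices to bound the expectation of (\ref{eqLoss}), with $I=I_1$, from below
by $c\tau T^{-4/5}$. We must do so for each $j\in I_1$ and each configuration on the segment
from $\hat y$ to $y$. Fix these, and let $y$, $S$ and $\xi$ now refer to that configuration.

Let $e$ be the edge near $y_j$, and put $\eta:=T^{11/10}$ and $\eta':=2T$. Consider the point
$e+i\eta$ and the points $e'+i\eta'$, where $e'$ runs over the one or two edges. Moving the
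particles in $I_1$ changes $m$ at these points by $O(K_1/T)$. So by Lemma \ref{lemRig}(1) and
Chebyshev's inequality, $|S-g-v_t|\le1$ at all of them with probability $1-o(1)$. By (P3), we
then have $\im(1/S(z))\asymp\tau(\im z/A)^{1/2}$ at these points.

On $\cW$, (\ref{eqJump}) puts each $\xi_i$ with $i\in I_1$ within $\eta'$ of an edge. Hence
(\ref{eqInvS}) gives
$$
\sum_{i\in I_1}c_i\le2\eta'\sum_{e'}\im\frac1{S(e'+i\eta')}\le C\tau A^{-1/2}T^{3/2}.
$$
Since $(\xi_i-y_j)^2\le2|e+i\eta-\xi_i|^2$ for every $i$, a second use of (\ref{eqInvS}) shows
that (\ref{eqLoss}) is at least
$$
\frac{w_j}2\Big(\frac1\eta\im\frac1{S(e+i\eta)}-\frac1{\eta^2}\sum_{i\in I_1}c_i\Big)
\ge\frac{cw_j\tau}{(A\eta)^{1/2}}\ge cw_j\tau T^{-4/5}.
$$
This holds with probability $1-o(1)$. As (\ref{eqLoss}) is never negative and
$\PP[w_j\ge1]>0$, we obtain (\ref{eqDecay}).

\smallskip
\emph{Step 5: conclusion.} Let $V_t^*$ equal $V_t$ if all times in $[-T,t]$ are good and $\cW$
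has held in every step between them. Let $V_t^*:=0$ otherwise. With overwhelming probability,
$V_t^*=V_t$ for all $|t|\le T$. The variables $W$ and $\delta$ are conditionally independent, and
$\E W\le CT^3$. So (\ref{eqDelta}) gives $2|I_1|\,\E[W\delta]\le T^{-23/10}$. Since
$$
(\xi_j-\tilde\xi_j-\varepsilon)_+\le(\xi_j-\hat\xi_j)+(\hat\xi_j-\tilde\xi_j-\varepsilon)_+,
$$
Steps 3 and 4 give
$$
\E\big[V^*_{t+\tau}\,\big|\,\text{past}\big]\le
\big(1-c\tau T^{-4/5}1_{t\le-T/2}\big)V_t^*+\tau T^{-23/10}.
$$
Initially $V^*\le T^3$, by (\ref{eqR2}). So at the first time in $[-T/2,T]$ we have
$\E V^*\le T^3e^{-cT^{1/5}}+T^{-13/10}$. From then on, $V_t^*+(T-t)T^{-23/10}$ is a non-negative
supermartingale. By the maximal inequality, $V_t^*\le\varepsilon$ on $[-T/2,T]$, outside an
event of probability at most $CT^{-13/10}/\varepsilon=o(T^{-1})$. Exchanging the roles of the two
chains, and using (\ref{eqR1}) for the labels outside $I_1$, completes the proof. \qed

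\section{Dyson Brownian motion with general initial data}\label{secD}

Because $g$ is arbitrary in (\ref{eqUniv}), the result also applies in continuous time. Let $Y$
solve (\ref{eqDBM}) from $x^{(n)}$. Assume Hypothesis \ref{hypTop}, except that $\mu$ may now be
a point mass and $G_\mu(\omega_*)$ may vanish. After a reflection, $G_\mu''(\omega_*)\ge0$. If
this is positive, set $\kappa:=2$ and take any $\omega_n\to\omega_*$. Otherwise set $\kappa:=3$,
and let $\omega_n$ be the zero of $G_n''$ near $\omega_*$, which exists because
$G_\mu'''(\omega_*)<0$. Write $a_i:=G_n^{(i)}(\omega_n)$, and put
$$
t_n:=\frac1{n|a_1|},\qquad
s_n:=\Big(\frac{|a_\kappa|}{\kappa!\,|a_1|^{\kappa+1}n^\kappa}\Big)^{1/(\kappa+1)},\qquad
p_n:=\#\{i:x_i^{(n)}>\omega_n\}.
$$

\begin{thm}
For every $\beta>0$, the process
$$
s_n^{-1}\big(Y_{p_n+j}(t_n+s_n^2t)-\omega_n-na_0(t_n+s_n^2t)\big)
$$
converges to $\cA^\beta$ if $\kappa=2$ (with $j\ge1$), and to $\cP^\beta$ if $\kappa=3$ (with
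$j\in\Z$).
\end{thm}

\begin{proof}
Consider the chain started from $(x^{(n)}-\omega_n)/s_n$, with $h:=g-ns_na_0$,
$T_0:=\tau\lfloor t_n/(s_n^2\tau)\rfloor$ and $g\ge n$. Put $L:=cn^{1/(\kappa+1)}$. Inverting
$G_n$ near $\omega_n$, as in Lemma \ref{lemType}, the solution of $m_{-T_0}(\omega)=g+u$ is
$$\omega=-t_ns_n^{-2}u+u^\kappa+O(|u|^{\kappa+1}/L).$$
Substituting $u=g_v-g=v+O(|v|^2/n)$ shows that the chain has type $(\kappa,L)$, with $C_0$
independent of $n$ and $g$. For fixed $n$, Lemma \ref{lemDBM} shows that the chain converges to
the stated process as $g\to\infty$. Let $g=g_n$ grow sufficiently fast, and apply
(\ref{eqUniv}).
\end{proof}

For $\kappa=2$ and $\beta\ge1$, fixed time statements of this kind are in \cite{LY,AH}.

\end{document}
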